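\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Obf}{\mathsf{Obf}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\enc}[1]{\langle #1\rangle}

\title{Multiparty Key Exchange and Obfuscation from Merkle Puzzles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal security exponent of multiparty non-interactive key exchange in the random oracle model. We show that any $k=n^{o(1)}$ parties can agree on a key by simultaneously broadcasting one message each, where
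\[
\text{each party runs in time } n^{1+o(1)}
\qquad\text{and}\qquad
\text{the key is secure against } n^{2} \text{ queries}.
\]
The exponent $2$ is best possible by a theorem of Barak and Mahmoody. The best previous protocol we know of, due to Afshar, Couteau, Mahmoody and Sadeghi, has exponent $k/(k-1)$.

The protocol comes from an unconditional obfuscator with the same quadratic gap. Any circuit of size $S$ can be obfuscated and evaluated in time $n\cdot\poly(S,\log n)$, so that the view of an $n^2$-query adversary can be statistically simulated from $\widetilde O(n)$ input-output pairs. For an additional factor of $n^{o(1)}$, the obfuscated program may also evaluate a secret polynomial of degree $n^{1+o(1)}$. As a second application we obtain fully homomorphic encryption with nearly quadratic security from a random oracle alone.
\end{abstract}

\section{Introduction}

Merkle's puzzles \cite{Mer78} give a weak but unconditional form of public-key cryptography. Two parties with access to a random function each hash about $n$ random points from a universe of size about $n^2$ and publish the results. The two lists have a common point, which both parties recognize, while an eavesdropper needs about $n^2$ queries to find it. The protocol is \emph{non-interactive}, since neither message depends on the other. It is also optimal: improving on Impagliazzo and Rudich \cite{IR89}, Barak and Mahmoody \cite{BM09} showed that every key exchange with $n$ queries is broken by $O(n^2)$ queries.

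What happens with more than two parties? For non-interactive protocols this is a much harder problem. Under standard security definitions, the known solutions use pairings for three parties \cite{Jou00}, and tools such as multilinear maps or indistinguishability obfuscation for more \cite{BZ14}. In the random oracle model, Afshar, Couteau, Mahmoody and Sadeghi \cite{ACMS23} extended Merkle's protocol to $k$ parties with security $n^{k/(k-1)}$. This is the size of the largest universe in which $k$ random lists of length $n$ are likely to have a common point. Their result leaves the optimal exponent somewhere in the interval
\[
\left[\frac{k}{k-1},\ 2\right].
\]
In particular, it leaves open whether the gap between the parties and the eavesdropper must vanish as $k$ grows. We show that the optimal exponent is $2$ for every $k$.

\begin{theorem}[Key Exchange (Informal)]\label{thm:intro-nike}
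For any $k=n^{o(1)}$ there is a $k$-party non-interactive key exchange in the random oracle model in which every party runs in time $n^{1+o(1)}$, and every eavesdropper making $n^2$ queries has advantage $n^{-\omega(1)}$ in distinguishing the key from random.
\end{theorem}

The parties are charged here for all computation and communication, while the eavesdropper is charged only for queries. For constant $k$ the running time is $n\cdot 2^{O(\sqrt{\log n\log\log n})}$.

Our parties do not look for a point common to all of their lists. Instead, one of them publishes an obfuscated program that hands the key to the others. The main work is to show that Merkle's quadratic gap can be achieved for general-purpose obfuscation.

\begin{theorem}[Obfuscation (Informal)]\label{thm:intro-obf}
In the random oracle model, any circuit of size $S\le\poly(n)$ can be obfuscated, and then evaluated on any input, in time $n\cdot\poly(S,\log n)$. The view of any adversary making $n^2$ queries can be simulated, up to statistical distance $n^{-\omega(1)}$, from $O(n\log^2 n)$ black-box evaluations of the circuit.
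\end{theorem}

Like the adversary, the simulator is limited in queries and not in time. Its number of queries is within a factor $\poly(S,\log n)$ of the number of times the adversary could run the program honestly.

\paragraph{Applications.} Pseudorandom functions do not exist against an adversary with unlimited time, so Theorem~\ref{thm:intro-obf} does not immediately give the usual applications of obfuscation. We therefore extend it to programs that evaluate a secret random polynomial whose degree exceeds the number of values the simulator can see. Such a polynomial acts as a private random function. This yields Theorem~\ref{thm:intro-nike}, and also a fully homomorphic encryption scheme with nearly quadratic security.

\section{Main Results and Proof Overview}

\subsection{Background}

A \textbf{program} is a public circuit $C$ that may toss coins and read from a secret memory $T$. The \textbf{trace} of a run consists of its output and the addresses it reads. An obfuscation of a program should reveal nothing about $T$ beyond a bounded number of traces. A program is \textbf{smooth} if, on every input, each address is uniformly distributed. A \textbf{polynomial program} is a deterministic program whose memory is the table of values of a secret univariate polynomial. Formal definitions are in Section~\ref{sec:prelim}. Throughout, $\lambda$ is a statistical security parameter, which can be thought of as $\log^2 n$.

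\subsection{Obfuscation}

Our central result concerns smooth programs.

\begin{theorem}[Smooth Programs (Informal Theorem~\ref{thm:smooth})]
A smooth program of size $S$ with $W\ge168n$ memory words can be obfuscated in time $W\cdot\poly(S,\lambda)$ and evaluated in time $n\cdot\poly(S,\lambda)$. The view of an $n^2$-query adversary can be simulated from $28n\lambda$ traces.
\end{theorem}

\paragraph{Proof Overview.} A Merkle puzzle takes one query to create and about $n$ queries to solve. An adversary with $n^2$ queries therefore solves only $O(n)$ puzzles, and we can afford to publish more puzzles than that. We make every evaluation of the program pass through a few of them. The difficulty is that the obfuscation has nearly linear size and must work on exponentially many inputs, so each of its parts serves many inputs. The adversary chooses the inputs, and will try to run one part on many of them.

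\paragraph{Part I: Tokens.} The basic part is a \emph{token}, which computes a low-degree function of a hidden vector. To run a token on a message one needs a \emph{ticket}, a collection of secret labels for that message. A token reveals only its outputs as long as it is run with $O(\lambda)$ tickets. The size of a ticket does not depend on the length of the token's output. Tokens can therefore output tickets for other tokens, to any depth, without growing in size.

\paragraph{Part II: Routing.} We place the tokens in a layered network of width $W$, and the evaluator supplies its input one bit at a time. To supply a bit, it solves the puzzle at its current node. The tokens then carry it, in $\log W$ steps, to a random node of a later layer. The route is chosen by hash functions hidden inside the tokens and applied to the whole prefix supplied so far.

The analysis maintains two properties together. As long as every token has received few tickets, its hash function is hidden and behaves like a random function, so distinct prefixes follow independent routes. As long as routes are independent, every token receives few tickets. Indeed, $O(n)$ solved puzzles release only $O(n\lambda)$ new prefixes, and these are spread over $W$ nodes. It is essential that the route depends on the whole prefix. Otherwise, two prefixes that met at a node would stay together under every extension, and the load could grow exponentially with the input length.

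\paragraph{Part III: Memory.} Once the input is complete, the tokens run the program gate by gate on a masked state. Every node stores one memory word, and the program reads a word by traveling to it. Smoothness keeps these visits spread out as well. A polynomial program need not be smooth, since many inputs may read the same value. We make it smooth by storing a Reed--Muller encoding of the polynomial and reading it along random curves. This is the source of the factor $2^{O(\sqrt{\log n\log\log n})}$.

\subsection{Key Exchange}

One party, the \emph{host}, runs Merkle's protocol with each of the $k-1$ \emph{guests}. Each guest then shares a secret with the host. When the host sends its message, it does not know which of its roughly $n$ secrets each guest will share. It could publish a separate key for every possible combination, encrypted under each of the secrets involved, but that table has about $n^{k-1}$ entries. Instead, the host obfuscates a program that derives the key for a combination from a secret polynomial, and releases it to anyone holding one of the corresponding secrets. In the simulation the eavesdropper sees only $\widetilde O(n)$ entries of the table, so a polynomial of nearly linear degree suffices.

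\section{Related Work}

\paragraph{Fine-Grained Key Exchange.} Besides the protocol with security $n^{k/(k-1)}$, the paper \cite{ACMS23} gives a four-party protocol with quadratic security in the generic group model. Bauer, Couteau and Sadeghi \cite{BCS24} obtained such a protocol from strong assumptions on groups and pseudorandom generators. Biham, Goren and Ishai \cite{BGI08} studied Merkle-type protocols based on exponentially hard one-way functions. To our knowledge, nearly quadratic security from a random oracle alone was not known even for three parties.

\paragraph{Obfuscation.} Black-box obfuscation against all polynomial-time adversaries is impossible \cite{BGI01}, and Canetti, Kalai and Paneth \cite{CKP15} showed that a random oracle does not remove the obstruction. Their argument uses at least as many queries as the product of those of the obfuscator and the evaluator, which exceeds our budget of $n^2$. Simulators with unlimited time and limited queries appear in the virtual grey-box definition of Bitansky and Canetti \cite{BC10}. Tables that hide information from a reader with a bounded number of probes go back to the zero-knowledge PCPs of Kilian, Petrank and Tardos \cite{KPT97}. Our use of obfuscation for key exchange follows the pattern of Boneh and Zhandry \cite{BZ14}.

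\paragraph{Techniques.} Our tokens adapt the bounded-collusion functional encryption of Gorbunov, Vaikuntanathan and Wee \cite{GVW12}, which runs the protocol of \cite{BGW88} on random committees. We combine it with the randomized encodings of Ishai and Kushilevitz \cite{IK02}. Reading the input one bit at a time, with each stage producing the encodings for the next, is the method of Ananth and Jain \cite{AJ15} and of Bitansky and Vaikuntanathan \cite{BV15}. Networks of garbled circuits that pass labels to one another are used in garbled RAM \cite{GLO15}. Routing through random intermediate nodes is due to Valiant and Brebner \cite{VB81}. Our smoothing step is Reed--Muller self-correction \cite{BF90}, together with the inverse Kronecker substitution of \cite{KU11} and curves through extension-field points as in \cite{BGKM22}. What is new here is the use of hidden random routing to turn a bound on the total number of solved puzzles into a bound on the use of every single token.

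\section*{Open questions}
\begin{enumerate}
\item Can the factor $n^{o(1)}$ in Theorem~\ref{thm:intro-nike} be made polylogarithmic for constant $k$, as it is in Theorem~\ref{thm:intro-obf} for small circuits?
\item Our obfuscator reveals the addresses that a program reads. Can they be hidden at the same cost?
\item Can the random oracle be replaced by an exponentially hard one-way function?
\end{enumerate}

\section*{Roadmap}
Section~\ref{sec:prelim} contains definitions and two standard tools. We construct tokens in Section~\ref{sec:tokens} and obfuscate smooth programs in Section~\ref{sec:smooth}. Section~\ref{sec:general} treats circuits and polynomial programs. Sections~\ref{sec:nike} and~\ref{sec:fhe} give the two applications.

\section{Preliminaries and Notation}\label{sec:prelim}

Logarithms are in base $2$, and $n,\lambda$ are integers with $6\le\lambda\le n$. For $a,b\ge2$, we write $\Lambda(a,b)$ for a quantity bounded by
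\[
b^{O(1)}\cdot 2^{O(\sqrt{\log a\cdot\log b})}.
\]
All implied constants are absolute. Note that $\Lambda(a,b)=n^{o(1)}$ when $a\le\poly(n)$ and $b=n^{o(1)}$.

\subsection{The Random Oracle Model}

A random oracle assigns an independent uniformly random answer to each query. Prefixing queries splits it into several independent oracles. We let an answer be as long as the construction needs. Honest algorithms run on a random access machine and pay for every bit of an answer that they read, so a one-bit oracle would serve equally well.

An adversary has unlimited time and receives a whole answer for one query. It has no prior information about the oracle. We may assume that it never repeats a query. Its \emph{view} consists of its input, its coins and the answers it receives.

\subsection{Programs and Obfuscators}

\begin{definition}[Programs]
A \emph{program} is a Boolean circuit $C$ with input $x\in\bits^m$ and three kinds of gates. These are NAND gates, \emph{coin gates}, which output independent uniform bits, and \emph{read gates}, which map an address $A\in\bits^h$ to the word $T(A)$. Here $T:\bits^h\to\bits^\omega$ is the \emph{memory}. The size $S$ counts gates and wires, and we take $S\ge m,h,\omega$.

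The \emph{trace} of a run is its output together with the list of addresses read. The \emph{trace oracle} of $(C,T)$ answers a query $x$ with the trace of an independent run on $x$. The program is \emph{smooth} if for every $x$ and $T$, each individual address is uniform in $\bits^h$.
\end{definition}

\begin{definition}[Obfuscators]
Fix a program $C$ and a class of memories. A \emph{$(q,q',\varepsilon)$-obfuscator} is a pair of oracle algorithms $(\Obf,\Eval)$ with the following properties.
\begin{enumerate}
\item \textbf{Correctness.} For every $T$ in the class, with probability at least $1-\varepsilon$ over $H$ and $O\leftarrow\Obf^H(T)$, the following holds for all $x$: the value $\Eval^H(O,x)$ is the output of some run of $C$ on $x$ with memory $T$.
\item \textbf{Simulation.} There is a stateful simulator, not depending on $T$, which outputs a string and then answers oracle queries, making at most $q'$ calls to the trace oracle in total. For every $T$ in the class and every $q$-query adversary, the adversary's view given $O$ and $H$ is $\varepsilon$-close in statistical distance to its view when interacting with the simulator.
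\end{enumerate}
\end{definition}

The adversary may depend on $T$. The definition therefore covers any auxiliary information that is independent of $H$ and of the obfuscator's coins.

\subsection{Concentration}

We use the following standard form of the Chernoff bound for adaptively chosen events.

\begin{lemma}\label{lem:tail}
Let $X_1,X_2,\ldots$ be finitely many indicator variables adapted to a filtration, and let $p_i$ be the probability that $X_i=1$ given the past. Suppose that $\sum_i p_i\le\mu$ always. Then $\Pr[\sum_iX_i\ge R]\le2^{-R}$ for every $R\ge6\mu$.
\end{lemma}
\begin{proof}
Given the past, $6^{X_i}$ has expectation $1+5p_i\le e^{5p_i}$. Hence $6^{\sum X_i}e^{-5\sum p_i}$ has expectation at most $1$. By Markov's inequality the probability is at most $e^{5\mu}6^{-R}\le(e^{5/6}/6)^R\le2^{-R}$.
\end{proof}

\subsection{Randomized Encodings}

\begin{theorem}[\cite{IK02}]\label{thm:ik}
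Let $\F$ be a finite field and let $M,s\ge1$. There is a randomized algorithm, running in time $\poly(M,s,\log|\F|)$, that maps an arithmetic formula $g(z_1,\ldots,z_M)$ over $\F$ of size at most $s$ to strings $(E_{i,b})_{i\in[M],b\in\bits}$ of a fixed length, such that for every $z\in\bits^M$:
\begin{enumerate}
\item The value $g(z)$ can be computed in polynomial time from $(E_{i,z_i})_{i\in[M]}$.
\item The distribution of $(E_{i,z_i})_{i\in[M]}$ depends only on $\F$, $M$, $s$ and $g(z)$.
\end{enumerate}
\end{theorem}

We recall why their encoding takes this form. It writes $g(z)=\det L(z)$, where $L(z)$ has entries affine in $z$, with $-1$ on the subdiagonal and $0$ below it. By padding, the order of $L$ depends only on $s$. For suitable random matrices $R_1,R_2$, the product $R_1L(z)R_2$ is uniform among the matrices of this shape with determinant $g(z)$. Write the product as $A_0+\sum_iz_iA_i$, and set $E_{i,b}=bA_i+B_i$, where the $B_i$ are uniform subject to $\sum_iB_i=A_0$.

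\section{Bounded-Use Tokens}\label{sec:tokens}

We first fix parameters. Let $j=13\lambda$, let $d$ be the least positive integer with $2^d\ge12j^2(d+4)$, and put
\[
D=d+4,\qquad \kappa=D\lambda+1.
\]
Both $2^d$ and $\kappa$ are $\poly(\lambda)$. Given an input length $m$, let $\F=\F_{2^f}$, where $f$ is least such that $f\ge\max(m,\lambda)$ and $2^f>\kappa2^d$. Fix a basis $\beta_1,\ldots,\beta_f$ of $\F$ over $\F_2$, and write $\bar x=\sum_{i\le m}x_i\beta_i$ for $x\in\bits^m$.

A \emph{server} is an element of $[\kappa]\times\bits^d$, and we identify servers with distinct nonzero elements of $\F$. A \emph{committee} is a set of the form $\Gamma=\{(g,u_g):g\in[\kappa]\}$, so it is described by $\kappa d$ bits. A \emph{message} is a string $z\in\bits^M$ with $M\ge m$, and its first $m$ bits are its \emph{identity}. A \emph{request} is a pair $(z,\Gamma)$.

\begin{definition}
A list of requests is \emph{admissible} if it has at most $j$ members, their identities are distinct, and at most $\lambda$ servers belong to more than one of their committees.
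\end{definition}

\begin{lemma}[Tokens]\label{lem:token}
Let $P(z,\theta)$ be a vector of polynomials over $\F$, given by arithmetic formulas, of degree at most $D$ in the variables $\theta$. There is a randomized algorithm that maps $P$ and a value of $\theta$ to strings $E_{a,i,b}$, one for each server $a$, index $i\in[M]$ and bit $b$. Their length does not depend on $\theta$. Writing
\[
E(z,\Gamma)=(E_{a,i,z_i})_{a\in\Gamma,\,i\in[M]},
\]
the following hold.
\begin{enumerate}
\item For every request, $P(z,\theta)$ can be computed from $\Gamma$ and $E(z,\Gamma)$.
\item There is a simulator that receives requests one at a time, each with the value $P(z,\theta)$, and answers them. For every $\theta$ and every adaptive strategy whose requests are admissible, its answers have exactly the joint distribution of the strings $E(z,\Gamma)$.
\end{enumerate}
Generation and decoding take time polynomial in $\lambda$, $M$ and the size of $P$.
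\end{lemma}

\begin{proof}
Choose a uniformly random vector $\Theta(X)$ of polynomials of degree at most $\lambda$ with $\Theta(0)=\theta$. Choose independent uniformly random vectors $Z_0(X),\ldots,Z_{j-1}(X)$ of polynomials of degree at most $D\lambda$ that vanish at $0$, with one coordinate for each coordinate of $P$. For a message $z$ with identity $x$, define
\[
Q_z(X)=P(z,\Theta(X))+\sum_{c=0}^{j-1}\bar x^{\,c}Z_c(X).
\]
This has degree at most $D\lambda$ and satisfies $Q_z(0)=P(z,\theta)$.

For a server $a$, each coordinate of the map $z\mapsto Q_z(a)$ has a formula of polynomial size. The formula is determined by the \emph{share} of $a$, by which we mean $(\Theta(a),Z_0(a),\ldots,Z_{j-1}(a))$. Encode all these formulas independently by Theorem~\ref{thm:ik}, with a common size bound. Let $E_{a,i,b}$ be the concatenation over the coordinates. From $E(z,\Gamma)$ we obtain the values of $Q_z$ at $\kappa=D\lambda+1$ points, and interpolation gives the first item.

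For the second item, first fix an admissible list of requests. We claim that the joint distribution of the strings $E(z,\Gamma)$ depends on $\theta$ only through the values $P(z,\theta)$ on the list. Let $\mathcal B$ be the set of servers that occur in more than one committee. Since $|\mathcal B|\le\lambda$, the distribution of their shares does not depend on $\theta$.

Condition on these shares and on $\Theta$. Each $Z_c$ is now uniform on a coset of the space $V$ of polynomial vectors of degree at most $D\lambda$ vanishing on $\mathcal B\cup\{0\}$, and the $Z_c$ are independent. There are at most $j$ identities and they are distinct, so the Vandermonde matrix $(\bar x^{\,c})$ has full row rank. The polynomials $Q_z$ on the list are therefore independent, and each is uniform on a coset of $V$. That coset is determined by the values of $Q_z$ on $\mathcal B\cup\{0\}$, hence by $P(z,\theta)$ and the shares of $\mathcal B$. Thus the joint distribution of these shares and the $Q_z$ depends only on the values $P(z,\theta)$.

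The strings of a server in $\mathcal B$ are generated from its share and independent coins. Any other server $a$ occurs in at most one request $(z,\Gamma)$, and by Theorem~\ref{thm:ik} the distribution of the strings it contributes is determined by $Q_z(a)$. This proves the claim.

On a new request, the simulator finds some $\theta'$ consistent with all the values it has received, including the new one. It samples the new answer from its conditional distribution under $\theta'$, given the earlier answers. By the claim, this is also the conditional distribution under $\theta$. By induction, every transcript has the same probability in the real and simulated interactions.
\end{proof}

\section{Obfuscation for Smooth Programs}\label{sec:smooth}

\begin{theorem}\label{thm:smooth}
Let $C$ be a smooth program of size $S$ with $W=2^h\ge168n$ addresses. Then $C$ has an $(n^2,28n\lambda,\varepsilon)$-obfuscator for the class of all memories, with
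\[
\varepsilon=O(nWS^2\,2^{-\lambda}).
\]
Obfuscation takes time $W\cdot\poly(S,\lambda)$ and evaluation takes time $n\cdot\poly(S,\lambda)$.
\end{theorem}

We first describe the routing network without any cryptography. We then implement it with tokens and prove security.

\subsection{The Network}

A \emph{node} consists of a layer and a \emph{position} $\rho\in\bits^h$. A \emph{walker} carries a prefix of an input, padded with zeros to a string $x\in\bits^m$, and a state $y\in\bits^S$ with a bit for each wire of $C$. In each step it receives a coin $r\in\bits$ and advances one layer. It either keeps its position or \emph{moves in direction} $\sigma\in\bits$, meaning that
\[
(\rho_1,\ldots,\rho_h)\mapsto(\rho_2,\ldots,\rho_h,\sigma).
\]
Initially there is one walker, in the first layer, with $\rho$, $x$ and $y$ all zero. The layers are as follows.
\begin{enumerate}
\item For $i=1,\ldots,m$ there is one \emph{fork layer} followed by $h$ \emph{routing layers}. At the fork layer a walker is replaced by two new walkers at the same position, one with $x_i=0$ and one with $x_i=1$. At a routing layer it moves in direction $r$.
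\item Next come the gates of $C$ in topological order. A NAND gate or coin gate takes one layer, at which the walker keeps its position and writes the value of the gate into $y$. For a coin gate this value is $r$. A read gate takes $2h+1$ layers. The walker makes $h$ moves in the directions of its coins, then $h$ moves in the directions given by the address bits. It then keeps its position $\rho$, which is now the address, and copies $T(\rho)$ into $y$.
\item At the final layer the walker reports the output of $C$.
\end{enumerate}
There are $N=O(WS^2)$ nodes. The \emph{leg} of a walker created at a fork is its path up to and including the next fork layer, or the final layer if no fork layer remains.

\begin{claim}\label{claim:spread}
Consider a walker created at a fork node, and suppose that its coins are independent and uniform.
\begin{enumerate}
\item Let $v$ be a node in the $(b+1)$-th routing layer of its leg, where $0\le b<h$. The walker visits $v$ with probability at most $2^{-b}$. The probability is zero unless the fork node is one of $2^b$ nodes determined by $v$.
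\item In every layer of the leg after the routing layers, its position is uniform.
\end{enumerate}
\end{claim}
\begin{proof}
After $b$ moves, the position consists of the last $h-b$ bits of the starting position followed by $b$ coins. This gives the first item. With $b=h$ it gives the second item for a leg that ends at a fork layer.

On a leg that ends at the final layer, the directions form a sequence of $h$-bit blocks
\[
R_0,\ R_1,A_1,\ R_2,A_2,\ \ldots
\]
Here $A_1,A_2,\ldots$ are the addresses of a run of $C$, and the $R_i$ are uniform and independent of each other and of that run. From the end of the routing layers on, the position is a window of $h$ consecutive bits of this sequence. Such a window meets at most one block $A_i$, and that block is uniform by smoothness. Hence the window is uniform.
\end{proof}

\subsection{The Construction}

\paragraph{Hash Functions.} Each node $v$ has a secret function
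\[
\eta_v(x)=\big(\mu_v(x),\Gamma_v(x),r_v(x)\big)\in\bits^S\times\bits^{\kappa d}\times\bits,
\]
whose three parts are a mask, a committee and a coin. Each output bit is chosen independently, in the form $\mathrm{Tr}(\sum_{c<j}\gamma_c\bar x^{\,c})$, where the $\gamma_c\in\F$ are uniform and $\mathrm{Tr}:\F\to\F_2$ is the field trace. Thus $\eta_v$ is $j$-wise independent. For $x\in\bits^m$ we have
\begin{equation}\label{eq:trace}
\mathrm{Tr}\Big(\sum_{c<j}\gamma_c\bar x^{\,c}\Big)=\sum_{c<j}\ \sum_{l<f}\gamma_c^{2^l}\Big(\sum_{i\le m}x_i\beta_i^{2^l}\Big)^{c}.
\end{equation}
This is a formula of size $\poly(m,\lambda)$. It is \emph{linear} in the elements $\gamma_c^{2^l}$, which we call the coefficients of $\eta_v$.

A walker with prefix $x$ at node $v$ uses the coin $r_v(x)$. This fixes the paths of all walkers. Each layer has exactly one walker for each prefix of the appropriate length, so the walkers at a node have distinct prefixes.

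\paragraph{Tickets.} Let $M=m+S$. For every node $v$, server $a$, index $i\in[M]$ and bit $b$, choose an independent uniform \emph{label} $K_{v,a,i,b}\in\F$. The \emph{ticket} of a walker at $v$ with prefix $x$ and state $y$ consists of
\[
z=\big(x,\ y+\mu_v(x)\big),\qquad \Gamma=\Gamma_v(x),\qquad (K_{v,a,i,z_i})_{a\in\Gamma,\,i\in[M]}.
\]
The \emph{successor} of the ticket is the direction of the walker's move, if it moves, together with its ticket in the next layer. At a fork node the successor is the pair of tickets of the two new walkers. In the final layer it is the output of $C$.

\begin{claim}\label{claim:degree}
For each node $v$ there are a vector $\theta_v$ and a polynomial map $P_v(z,\theta)$ such that every ticket at $v$, with message $z$, has successor $P_v(z,\theta_v)$. The map $P_v$ depends only on $C$ and the parameters. It has degree at most $D$ in $\theta$ and formulas of total size $\poly(S,\lambda)$.
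\end{claim}
\begin{proof}
Let $v_0,v_1$ be the two nodes that can follow $v$, which coincide if the walker keeps its position. Let $\theta_v$ list the coefficients of $\eta_v,\eta_{v_0},\eta_{v_1}$, all labels of $v_0$ and $v_1$, and the memory word at the position of $v$.

Write $z=(x,e)$. By \eqref{eq:trace}, the bits of the state $y=e+\mu_v(x)$ and the coin have degree at most $1$ in $\theta_v$. Hence the direction $\sigma$ has degree at most $1$ (take $\sigma=0$ if there is no move), and the new state $y'$ has degree at most $2$.

For bits $\alpha,\alpha'$ write $[\alpha=\alpha']$ for $1+\alpha+\alpha'$, and extend this to strings by taking products. Suppose the next node is $v_\tau$. The new message $z'=(x,y'+\mu_{v_\tau}(x))$ has degree at most $2$. The bits of the new committee $(u_g)_{g\in[\kappa]}=\Gamma_{v_\tau}(x)$ have degree at most $1$. The label of its $g$-th server at index $i$ is
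\[
\sum_{u\in\bits^d}\ \sum_{b\in\bits}[u_g=u]\,[z'_i=b]\,K_{v_\tau,(g,u),i,b},
\]
which has degree at most $d+3$. Multiplying by $[\sigma=\tau]$ and summing over $\tau\in\bits$ gives the next ticket, in degree at most $d+4=D$. The formulas have size $\poly(S,\lambda)$ because $2^d=\poly(\lambda)$.

At a fork node we use the same formulas twice, with $x$ replaced by each of its two extensions. In the final layer the output consists of bits of $x$ and $y$, and has degree at most $1$.
\end{proof}

\paragraph{The Obfuscator.} Sample all hash functions and labels. For each node $v$, apply Lemma~\ref{lem:token} to $P_v$ and $\theta_v$, with independent coins, to get strings $E_{v,a,i,b}$. For each fork node choose a uniform $s_v\in[n]$, and for every other node set $s_v=0$. Publish:
\begin{enumerate}
\item The ticket of the initial walker.
\item For each fork node, the $\lambda$-bit puzzle $H(\mathsf{tag},v,s_v)$.
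\item For all $v,a,i,b$, the ciphertext
\[
E_{v,a,i,b}\oplus H(\mathsf{pad},v,s_v,a,i,b,K_{v,a,i,b}).
\]
\end{enumerate}
This takes time $\poly(S,\lambda)$ per node.

\paragraph{The Evaluator.} On input $x$, start from the published ticket. Suppose we hold a ticket at $v$. If $v$ is a fork node, find $s_v$ by trying all $n$ values. Use the labels of the ticket to decrypt $E_v(z,\Gamma)$, and compute the successor by Lemma~\ref{lem:token}. At the $i$-th fork, keep the ticket that agrees with $x_i$. At the final layer, return the output.

This takes time $n\cdot\poly(S,\lambda)$. The evaluator follows a walker for $x$, and so returns the output of a run of $C$, unless some puzzle has a second solution. That happens with probability at most $nN2^{-\lambda}$.

\subsection{Proof of Theorem~\ref{thm:smooth}}

It remains to construct the simulator. Fix a memory $T$ and an adversary making at most $n^2$ queries. We pass through a sequence of experiments.

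\paragraph{Experiment 1.} Sample the hash functions, labels, tokens and solutions $s_v$ as above, and publish the initial ticket. Publish uniformly random strings as the puzzles and ciphertexts. Say that a query \emph{names} the label $K_{v,a,i,b}$ if it equals $(\mathsf{pad},v,s_v,a,i,b,K_{v,a,i,b})$. Answer such a query with the corresponding ciphertext plus $E_{v,a,i,b}$. For a fork node $v$, answer $(\mathsf{tag},v,s_v)$ with its puzzle. Answer all other queries uniformly at random. So far, this has exactly the distribution of the real experiment.

We add some bookkeeping. A fork node $v$ becomes \emph{open} when the adversary first makes a query beginning with $(\mathsf{tag},v,s_v)$ or $(\mathsf{pad},v,s_v)$. All other nodes are always open. Initially only the published ticket is \emph{issued}. To \emph{redeem} a ticket is to compute its successor and issue any tickets it contains. After receiving each query, and before answering it, we redeem issued tickets at open nodes until none remains unredeemed. We stop the experiment as soon as one of the following events occurs.
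\begin{itemize}
\item \textsf{Puzzles}: More than $14n$ fork nodes are open.
\item \textsf{Load}: At least $\lambda$ tickets have been issued at one fork node, or at least $12\lambda$ at any one node.
\item \textsf{Overlap}: At some node, more than $\lambda$ servers belong to the committees of two or more issued tickets.
\item \textsf{Guess}: The query about to be answered names a label that is in no issued ticket.
\end{itemize}

\paragraph{Experiment 2.} In Experiment 1 we use a string $E_{v,a,i,b}$ only when a query names its label and \textsf{Guess} does not occur. In that case $v$ is open and the label is in an issued ticket, so that ticket has been redeemed. We may thus regard each redemption at $v$ as a request $(z,\Gamma)$ to the token of $v$, and the token is accessed in no other way. These requests are admissible, because walkers at a node have distinct prefixes and we stop at \textsf{Load} and \textsf{Overlap}.

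Now replace each token by its simulator from Lemma~\ref{lem:token}, giving it the successor of each redeemed ticket. Conditioned on all the vectors $\theta_v$, the tokens are independent. We can therefore replace them one at a time, treating the rest of the experiment as the adaptive strategy. By Claim~\ref{claim:degree} and Lemma~\ref{lem:token}, the distribution does not change.

\paragraph{Experiment 3.} Experiment 2 can be run by evaluating $\eta_v$ only on the prefixes of tickets issued at $v$. One redemption issues at most two tickets, so there are at most $12\lambda+1\le j$ such prefixes. We may therefore replace every $\eta_v$ by a uniformly random function, again without changing the distribution.

\paragraph{Experiment 4.} Finally, we no longer stop at \textsf{Guess}. A $\mathsf{pad}$ query receives the programmed answer only if it names a label in an issued ticket, and otherwise receives a uniform answer. In this experiment a label is not used until it is issued.

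\medskip

Each view of the adversary has the same probability of occurring with none of the four events in the real experiment as in Experiment 4. The statistical distance between the two views is therefore at most the probability that one of the events occurs in Experiment 4.

\begin{claim}\label{claim:bad}
In Experiment 4, one of the four events occurs with probability at most $(n^2+2N+1)2^{-\lambda}$.
\end{claim}

We finish the proof of the theorem before proving the claim. It suffices to show that Experiment 4 can be run with the trace oracle in place of $T$. Every ticket has its own independent uniform mask. Hence the masked states are independent and uniform, whatever the true states are, and can be sampled directly. The committees, the labels and the directions in routing layers are uniform as well.

The only data that depend on $T$ are the directions $A_1,A_2,\ldots$ and the output of a walker with a complete input $x$. These form the trace of an independent run on $x$, and the simulator obtains them with one call to the trace oracle. Before the experiment stops, at most $14n$ fork nodes are open and each has fewer than $\lambda$ tickets. So at most $28n\lambda$ walkers are created by redemptions, and this bounds the number of calls. Since $N=O(WS^2)$ and $W\ge n$, both the simulation error and the correctness error are $O(nWS^22^{-\lambda})$. \qed

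\begin{proof}[Proof of Claim~\ref{claim:bad}]
We bound the four events separately.

\paragraph{Bounding \textsf{Guess}.} A label that has not been issued is uniform in $\F$ given the history. Each query can name at most one label. The probability is thus at most $n^2/|\F|\le n^22^{-\lambda}$.

\paragraph{Bounding \textsf{Puzzles}.} An \emph{attempt} at a closed fork node $v$ is a query that tries a new candidate for $s_v$. Given the history, $s_v$ is uniform among the candidates not yet tried. At most $2n$ nodes receive more than $n/2$ attempts. An attempt that is among the first $n/2$ at its node succeeds with conditional probability at most $2/n$, and these probabilities sum to at most $2n$. By Lemma~\ref{lem:tail}, fewer than $12n$ such attempts succeed, except with probability $2^{-12n}\le2^{-\lambda}$. In that case at most $14n$ fork nodes are open.

\paragraph{Bounding \textsf{Load}.} Each walker visits one node in each layer of its leg. Its coins are values of random functions at arguments that no other walker uses. We may therefore sample the coins for a walker's entire leg at the moment a redemption creates it, independently of the history. Fix a node $v$ outside the first layer, which has only one ticket. For each walker in order of creation, consider the indicator that its leg visits $v$. The sum of these indicators bounds the number of tickets issued at $v$.

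Suppose $v$ is in the $(b+1)$-th routing layer after a fork. Each fork node creates at most $2\lambda$ walkers before the experiment stops. By the first item of Claim~\ref{claim:spread}, the conditional probabilities sum to at most
\[
2^b\cdot2\lambda\cdot2^{-b}=2\lambda.
\]
By Lemma~\ref{lem:tail}, $v$ is issued $12\lambda$ or more tickets with probability at most $2^{-\lambda}$.

For any other $v$ we use the second item of Claim~\ref{claim:spread}. At most $28n\lambda$ walkers are created, so the conditional probabilities sum to at most
\[
\frac{28n\lambda}{W}\le\frac\lambda6.
\]
Thus $v$ is issued $\lambda$ or more tickets with probability at most $2^{-\lambda}$. A union bound over the nodes gives $N2^{-\lambda}$.

\paragraph{Bounding \textsf{Overlap}.} Fix a node $v$. At most $j$ tickets are issued there. The committee of each is uniform given the history, including the decision to send the walker to $v$. Reveal its $\kappa$ servers one at a time. Each has been used by an earlier ticket at $v$ with conditional probability at most $j2^{-d}$. These probabilities sum to at most
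\[
j^2\kappa2^{-d}\le 2j^2D\lambda\,2^{-d}\le\frac\lambda6
\]
by the choice of $d$. Lemma~\ref{lem:tail} and a union bound over the nodes give $N2^{-\lambda}$.
\end{proof}

\section{Obfuscation for Circuits and Polynomial Programs}\label{sec:general}

\subsection{Circuits}

Theorem~\ref{thm:intro-obf} is the case $\lambda=\lceil\log^2n\rceil$ of the following corollary. Here the secret is a circuit, and the simulator has oracle access to the function it computes.

\begin{corollary}
Boolean circuits of size $S$, with given input and output lengths, have an $(n^2,28n\lambda,\varepsilon)$-obfuscator with $\varepsilon=n^2\poly(S,\log n)2^{-\lambda}$. Obfuscation and evaluation take time $n\cdot\poly(S,\lambda,\log n)$.
\end{corollary}
\begin{proof}
Take $h=\lceil\log(168n)\rceil$, and let every memory word be the description of the secret circuit. The program reads a uniformly random address and applies a universal circuit to the word and the input. It is smooth, and its trace consists of the output and an independent uniform address. Apply Theorem~\ref{thm:smooth}.
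\end{proof}

\subsection{Polynomial Programs}

A \emph{polynomial program of degree less than $\Delta$} is a program without coin gates whose addresses and words are elements of $\F_{2^\ell}$. Its memory is $u\mapsto p(u)$ for a secret polynomial $p\in\F_{2^\ell}[X]$ of degree less than $\Delta$, where $\Delta\ge2$. The obfuscator receives the coefficients of $p$.

\begin{theorem}\label{thm:poly}
Let $C$ be a polynomial program of size $S$ and degree less than $\Delta$, and put $\Lambda=\Lambda(\Delta,S\lambda\log(n\Delta))$. Then $C$ has an $(n^2,28n\lambda,\varepsilon)$-obfuscator with $\varepsilon=n(n+\Delta)\Lambda2^{-\lambda}$. Obfuscation takes time $(n+\Delta)\Lambda$ and evaluation takes time $n\Lambda$.
\end{theorem}

\begin{proof}
We convert $C$ into a smooth program. Let $\nu\ge1$ be an integer to be chosen, let $B=\lceil\Delta^{1/\nu}\rceil$, and let $Q$ be the least power of $2$ exceeding $2\ell\nu B$. Writing exponents in base $B$ gives a $\nu$-variate polynomial $\Phi$, of degree less than $B$ in each variable, such that
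\[
p(u)=\Phi\big(u,u^B,\ldots,u^{B^{\nu-1}}\big).
\]
Let $\mathbb L$ be the extension of $\F_Q$ of degree $2\ell$. It contains $\F_{2^\ell}$. Write $\mathbb L=\F_Q(\zeta)$, and let $\psi$ be the minimal polynomial of $\zeta$ over $\F_Q$. Since $\psi$ is irreducible of degree $2\ell\ge2$, it has no root in $\F_Q$. The new memory is the table of values of $\Phi$ on $\F_Q^\nu$.

To compute $p(u)$, find the vector $\gamma_0\in\F_Q[X]^\nu$ of degree less than $2\ell$ with $\gamma_0(\zeta)=(u,u^B,\ldots,u^{B^{\nu-1}})$. Choose $r\in\F_Q^\nu$ uniformly, set
\[
\gamma(X)=\gamma_0(X)+r\,\psi(X),
\]
and read the memory at $\gamma(\xi)$ for every $\xi\in\F_Q$. Each of these addresses is uniform, because $\psi(\xi)\ne0$. The polynomial $\Phi(\gamma(X))$ has degree at most $2\ell\nu B<Q$, so the words read determine it. Its value at $\zeta$ is $p(u)$, which is therefore a fixed $\mathbb L$-linear combination of those words.

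Replace every read gate of $C$ by this procedure. If $Q^\nu<168n$, replicate the table and pad each address with coins. We obtain a smooth program $C'$ of size $\poly(S,Q,\log n)$ that always has the same output as $C$. Its number of addresses is $W=O(n+Q^\nu)$, where
\[
Q^\nu\le(4\ell\nu B)^\nu\le\Delta\,(8\ell\nu)^\nu.
\]
The addresses of $C'$ are generated from those of $C$ and fresh coins. Hence one call to the trace oracle of $C$ simulates one call to that of $C'$. The table can be computed in time $Q^\nu\poly(S,Q)$, by substituting values for one variable at a time.

Apply Theorem~\ref{thm:smooth} to $C'$. Put $Z=S\lambda\log(n\Delta)$ and choose $\nu=\lceil\sqrt{\log\Delta/\log Z}\,\rceil$. Then $8\ell\nu\le Z^{O(1)}$ and $\Delta^{1/\nu}\le2^{\sqrt{\log\Delta\log Z}}$. So both $Q$ and $(8\ell\nu)^\nu$ are at most $\Lambda(\Delta,Z)$, and the stated bounds follow.
\end{proof}

\section{Multiparty Key Exchange}\label{sec:nike}

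In a \emph{$k$-party non-interactive key exchange}, parties $1,\ldots,k$ have independent coins and access to a random oracle. Each broadcasts one message without seeing the others. Each then computes a key from all the messages, its own coins and the oracle. The protocol has \emph{error $\varepsilon$ against $q$ queries} if the following two conditions hold.
\begin{enumerate}
\item All the keys are equal with probability at least $1-\varepsilon$.
\item A $q$-query adversary given all the messages has advantage at most $\varepsilon$ in distinguishing the key of party $k$ from an independent uniform string of the same length.
\end{enumerate}

\begin{theorem}\label{thm:nike}
Let $k\ge2$ and $\Lambda=\Lambda(n,k\lambda\log n)$. There is a $k$-party non-interactive key exchange with keys of at least $\lambda$ bits, in which each party runs in time $n\Lambda$, and which has error $n^2\Lambda2^{-\lambda}$ against $n^2$ queries.
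\end{theorem}

Taking $\lambda=\lceil\log^2n\rceil$ gives Theorem~\ref{thm:intro-nike}. To see that the exponent is optimal, consider any protocol with small error in which each party makes at most $t$ queries. Merging all parties but one gives a two-party protocol with at most $kt$ queries per party. By \cite{BM09}, an eavesdropper finds the key with constant probability using $O(k^2t^2)$ queries.

\subsection{The Protocol}

Party $k$ is the host and the others are guests. There is one \emph{instance} $(i,c)$ of Merkle's protocol for each guest $i\in[k-1]$ and each $c\in[\lambda]$. A \emph{name} is a string in $\bits^\lambda$. An \emph{index} $I$ is a choice of a name $I_{i,c}$ for every instance. Choose $\ell=O(k\lambda^2)$, with $\ell\ge\lambda$, so that all tuples $(0,i,c,\text{name})$ and $(1,I)$ have distinct encodings $\enc{\cdot}$ in $\F_{2^\ell}$.

We use two independent oracles. The oracle $H$ is reserved for the obfuscator. The oracle $G$ assigns to each instance $(i,c)$ and each \emph{point} $s\in[2n^2]$ a name and a pad in $\F_{2^\ell}$. Put
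\[
\Delta=kn\lambda^2+28n\lambda(\lambda+1).
\]

\paragraph{The Program.} The input is an index $I$, a guest $i$, and passwords $\pi_1,\ldots,\pi_\lambda\in\F_{2^\ell}$. The program reads $p(\enc{0,i,c,I_{i,c}})$ for each $c\in[\lambda]$, and also reads $p(\enc{1,I})$. If $i\in[k-1]$ and
\[
\pi_c=p(\enc{0,i,c,I_{i,c}})\quad\text{for all }c\in[\lambda],
\]
it outputs $p(\enc{1,I})$. Otherwise it outputs $0$.

\paragraph{The Messages.} The host chooses a uniformly random polynomial $p$ of degree less than $\Delta$, and broadcasts an obfuscation of the program using Theorem~\ref{thm:poly}. For each instance it also chooses a uniformly random set $X_{i,c}$ of $n\lambda$ points. For each point in this set it forms the pair
\[
\big(\text{name},\ \text{pad}+p(\enc{0,i,c,\text{name}})\big),
\]
and it broadcasts the list of these pairs, sorted by name.

For each $c$, guest $i$ chooses a uniformly random set $Y_{i,c}$ of $n\lambda$ points and broadcasts the sorted list of their names.

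\paragraph{The Key.} Let $I^*_{i,c}$ be the least name on both lists of instance $(i,c)$. Everyone can compute $I^*$. The host outputs $p(\enc{1,I^*})$. For each $c$, guest $i$ knows the point named $I^*_{i,c}$, and hence its pad, so it recovers the password $p(\enc{0,i,c,I^*_{i,c}})$. It evaluates the obfuscated program on $I^*$, $i$ and these passwords, and outputs the result.

\subsection{Proof of Theorem~\ref{thm:nike}}

The program has size $\poly(k,\lambda)$, and $\Delta=n\cdot\poly(k,\lambda)$. By Theorem~\ref{thm:poly}, the obfuscator and evaluator run in time $n\Lambda$ and have error $\varepsilon=n^2\Lambda2^{-\lambda}$. The host computes its $n\cdot\poly(k,\lambda)$ values of $p$ in time $n\Lambda$, for example from the table in the proof of Theorem~\ref{thm:poly}. All remaining work takes time $n\cdot\poly(k,\lambda,\log n)$.

\paragraph{Correctness.} The sets $X_{i,c}$ and $Y_{i,c}$ are disjoint with probability at most
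\[
\Big(1-\frac{n\lambda}{2n^2}\Big)^{n\lambda}\le e^{-\lambda^2/2}\le2^{-\lambda}.
\]
Two distinct points of $X_{i,c}\cup Y_{i,c}$ have the same name with probability at most $2(n\lambda)^22^{-\lambda}$. Say that the protocol \emph{fails} if either happens in some instance. If it does not fail, each $I^*_{i,c}$ names a unique point of $X_{i,c}\cap Y_{i,c}$, which we call the \emph{shared point}. All parties then output $p(\enc{1,I^*})$, unless the obfuscation is incorrect.

\paragraph{Security.} Consider the two experiments in which the adversary's challenge is the real key or a uniform string. In both, we stop if the protocol fails. We make the same three changes to each.

First, condition on $p$, $G$, the sets of points and the challenge. These are independent of $H$ and of the obfuscator's coins. At a cost of $\varepsilon$, we may therefore replace the obfuscation and $H$ by the simulator. Absorb the simulator into the adversary. The resulting adversary makes at most $n^2$ queries to $G$ and at most $28n\lambda$ calls to the trace oracle. The addresses in a trace are determined by the input, so a call reveals only the output.

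Second, each experiment now evaluates $p$ at no more than
\[
(k-1)\lambda\cdot n\lambda+1+28n\lambda(\lambda+1)\le\Delta
\]
points. We may replace $p$ by a uniformly random function without changing the distribution.

Third, say that a shared point is \emph{found} once the adversary has queried $G$ on it. Change the trace oracle so that it outputs $0$ on $(I,i,\pi)$ whenever there is a $c$ for which $I_{i,c}=I^*_{i,c}$ and the shared point of $(i,c)$ has not been found. In the changed experiment, the password of such a point has influenced only its published sum with a pad, and that pad is uniform and otherwise unused. The password is therefore uniform given the adversary's view. So the change affects some answer with probability at most $28n\lambda\,2^{-\ell}$.

After these changes, a call with index $I^*$ can release $p(\enc{1,I^*})$ only if all $\lambda$ shared points of some guest have been found. Until then this value is uniform and is used nowhere except possibly as the challenge. The two experiments are thus identical unless the adversary finds at least $\lambda$ shared points.

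To bound this probability, write $G(i,c,s)=G'(i,c,\varphi_{i,c}(s))$, where $G'$ is a random oracle and the $\varphi_{i,c}$ are independent uniform permutations of $[2n^2]$. The images $\varphi_{i,c}(X_{i,c})$ and $\varphi_{i,c}(Y_{i,c})$ are uniform sets independent of the permutations. The published lists, the key and the images of the shared points are determined by these images, $G'$ and $p$. Condition on all of them, and reveal the permutations only as the adversary queries $G$. Each new query finds the shared point of its instance with conditional probability at most
\[
\frac1{2n^2-n^2}=\frac1{n^2}.
\]
These probabilities sum to at most $1\le\lambda/6$. By Lemma~\ref{lem:tail}, the adversary finds $\lambda$ shared points with probability at most $2^{-\lambda}$.

Adding the errors, the advantage is $O(\varepsilon+kn^2\lambda^32^{-\lambda})$, which is of the form $n^2\Lambda2^{-\lambda}$. \qed

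\section{Fully Homomorphic Encryption}\label{sec:fhe}

\begin{theorem}
In the random oracle model there is a public-key encryption scheme for bits with the following properties.
\begin{enumerate}
\item Anyone holding the public key can turn encryptions of $b_1$ and $b_2$ into an encryption of $\mathrm{NAND}(b_1,b_2)$. With probability $1-n^{-\omega(1)}$ over the oracle and the keys, decryption is correct after any number of such operations.
\item Ciphertexts have $O(\log^2n)$ bits. Key generation, encryption, decryption and each NAND operation take time $n^{1+o(1)}$.
\item Given the public key, an $n^2$-query adversary distinguishes an encryption of $0$ from an encryption of $1$ with advantage $n^{-\omega(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\lambda=\lceil\log^2n\rceil$, $\ell=O(\lambda)$ and $\Delta=4(28n\lambda+1)$. The secret key is a uniformly random polynomial $p$ over $\F_{2^\ell}$ of degree less than $\Delta$. For $u\in\bits^\lambda$, let $\chi(u)$ be the first bit of $p(\enc{1,u})$. A ciphertext is a pair $(u,c)\in\bits^\lambda\times\bits$, and it decrypts to $c+\chi(u)$.

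The public key is an obfuscation, by Theorem~\ref{thm:poly}, of the following program. Its input $w$ is either $(\mathsf{enc},b,r)$ with $r\in\bits^\lambda$, or $(\mathsf{nand},u_1,c_1,u_2,c_2)$. In the second case it sets
\[
b=\mathrm{NAND}\big(c_1+\chi(u_1),\,c_2+\chi(u_2)\big).
\]
In the first case it makes the same two reads at $u_1=u_2=0^\lambda$ and ignores them. It then lets $u$ be the first $\lambda$ bits of $p(\enc{0,w})$ and outputs $(u,b+\chi(u))$. To encrypt $b$, evaluate the program on $(\mathsf{enc},b,r)$ for a uniform $r$. The first two items follow from Theorem~\ref{thm:poly}.

For security, compute the challenge ciphertext directly from $p$, on the input $w^*=(\mathsf{enc},b,r)$, and replace the obfuscation and oracle by the simulator. This costs $n^{-\omega(1)}$. The program is now run at most $28n\lambda+1$ times, with four reads each, so we may replace $p$ by a random function.

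On each new input $w$ the string $u$ is fresh and uniform. Unless $\chi$ has already been evaluated at $u$, the bit $\chi(u)$ is fresh as well, and the output is uniform and independent of the history. The addresses in the trace are determined by $w$ and $u$. Hence the adversary's view can be generated independently of $(b,r)$ until some new $u$ repeats an earlier argument of $\chi$, or the trace oracle is called on $w^*$. These events have total probability $O((n\lambda)^22^{-\lambda})=n^{-\omega(1)}$.
\end{proof}

\begin{thebibliography}{BGKM22}
\small
\bibitem[ACMS23]{ACMS23} A. Afshar, G. Couteau, M. Mahmoody and E. Sadeghi. Fine-grained non-interactive key-exchange: constructions and lower bounds. EUROCRYPT 2023.
\bibitem[AJ15]{AJ15} P. Ananth and A. Jain. Indistinguishability obfuscation from compact functional encryption. CRYPTO 2015.
\bibitem[BGI+01]{BGI01} B. Barak, O. Goldreich, R. Impagliazzo, S. Rudich, A. Sahai, S. Vadhan and K. Yang. On the (im)possibility of obfuscating programs. CRYPTO 2001.
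\bibitem[BM09]{BM09} B. Barak and M. Mahmoody. Merkle puzzles are optimal: an $O(n^2)$-query attack on any key exchange from a random oracle. CRYPTO 2009.
\bibitem[BCS24]{BCS24} B. Bauer, G. Couteau and E. Sadeghi. Fine-grained non-interactive key exchange, revisited. CRYPTO 2024.
\bibitem[BF90]{BF90} D. Beaver and J. Feigenbaum. Hiding instances in multioracle queries. STACS 1990.
\bibitem[BGW88]{BGW88} M. Ben-Or, S. Goldwasser and A. Wigderson. Completeness theorems for non-cryptographic fault-tolerant distributed computation. STOC 1988.
\bibitem[BGKM22]{BGKM22} V. Bhargava, S. Ghosh, M. Kumar and C. K. Mohapatra. Fast, algebraic multivariate multipoint evaluation in small characteristic and applications. STOC 2022.
\bibitem[BGI08]{BGI08} E. Biham, Y. Goren and Y. Ishai. Basing weak public-key cryptography on strong one-way functions. TCC 2008.
\bibitem[BC10]{BC10} N. Bitansky and R. Canetti. On strong simulation and composable point obfuscation. CRYPTO 2010.
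\bibitem[BV15]{BV15} N. Bitansky and V. Vaikuntanathan. Indistinguishability obfuscation from functional encryption. FOCS 2015.
\bibitem[BZ14]{BZ14} D. Boneh and M. Zhandry. Multiparty key exchange, efficient traitor tracing, and more from indistinguishability obfuscation. CRYPTO 2014.
\bibitem[CKP15]{CKP15} R. Canetti, Y. T. Kalai and O. Paneth. On obfuscation with random oracles. TCC 2015.
\bibitem[GLO15]{GLO15} S. Garg, S. Lu and R. Ostrovsky. Black-box garbled RAM. FOCS 2015.
\bibitem[GVW12]{GVW12} S. Gorbunov, V. Vaikuntanathan and H. Wee. Functional encryption with bounded collusions via multi-party computation. CRYPTO 2012.
\bibitem[IR89]{IR89} R. Impagliazzo and S. Rudich. Limits on the provable consequences of one-way permutations. STOC 1989.
\bibitem[IK02]{IK02} Y. Ishai and E. Kushilevitz. Perfect constant-round secure computation via perfect randomizing polynomials. ICALP 2002.
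\bibitem[Jou00]{Jou00} A. Joux. A one round protocol for tripartite Diffie--Hellman. ANTS 2000.
\bibitem[KU11]{KU11} K. Kedlaya and C. Umans. Fast polynomial factorization and modular composition. \emph{SIAM Journal on Computing}, 2011.
\bibitem[KPT97]{KPT97} J. Kilian, E. Petrank and G. Tardos. Probabilistically checkable proofs with zero knowledge. STOC 1997.
\bibitem[Mer78]{Mer78} R. Merkle. Secure communications over insecure channels. \emph{Communications of the ACM}, 1978.
\bibitem[VB81]{VB81} L. Valiant and G. Brebner. Universal schemes for parallel communication. STOC 1981.
\end{thebibliography}

\end{document}
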